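\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\renewcommand\P{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\BA{\mathbf{A}}
\newcommand\BG{\mathbf{G}}
\newcommand\BI{\mathbf{I}}
\newcommand\BK{\mathbf{K}}
\newcommand\BM{\mathbf{M}}
\newcommand\BP{\mathbf{P}}
\newcommand\BR{\mathbf{R}}
\newcommand\BS{\mathbf{S}}
\newcommand\BX{\mathbf{X}}
\newcommand\BY{\mathbf{Y}}
\newcommand\Bx{\mathbf{x}}
\newcommand\By{\mathbf{y}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\leak}{leak}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
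\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Anti-concentration and band matrices]{On the concentration of multi-affine forms and the circular law for random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random band matrix of width $W$ is an $n\times n$ matrix with iid entries within distance $W$ of the diagonal and zeros elsewhere. Its normalized eigenvalues are conjectured to obey the circular law as soon as $W\to\infty$. We prove this for every entry distribution with mean zero and unit variance, Bernoulli entries included. We also treat band matrices in any dimension $d$ when $W^d/\log^2n\to\infty$. The main tool is a comparison inequality for multi-affine forms that remains effective when the degree is large.
\end{abstract}

\maketitle

\section{Introduction}

Let $\BM$ be an $N\times N$ matrix with eigenvalues $\lambda_1,\dots,\lambda_N$. Its \emph{empirical spectral measure} is
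$$\mu_\BM:=\frac1N\sum_{i=1}^N\delta_{\lambda_i}.$$
We say that a sequence of random matrices \emph{obeys the circular law} if these measures converge weakly in probability to the uniform probability measure on the unit disk.

The basic example is a matrix filled with iid copies of a random variable $\xi$, called the \emph{atom variable}. The Gaussian case goes back to Ginibre and Mehta. For other atom variables, Girko \cite{Gir} proposed to study the singular values of the shifted matrices, and Bai \cite{Bai} carried this out under moment and density assumptions. A long series of works, surveyed in \cite{BC}, ended with the following theorem.

\begin{theorem}[Tao--Vu, \cite{TV}]\label{thm:TV}
If $\xi$ is a complex random variable with mean zero and unit variance, then the matrices $(\xi_{ij}/\sqrt n)_{i,j=1}^n$ built from iid copies of $\xi$ obey the circular law.
\end{theorem}

One expects the same limit when only a narrow band of entries is kept. For $2W+1\le n$, the \emph{periodic band matrix} of width $W$ has entries
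\begin{equation}\label{eq:band}
(\BX_n)_{ij}=\frac{\xi_{ij}}{\sqrt{2W+1}}\,\mathbf 1_{\{|i-j|\le W\}},\qquad i,j\in\Z/n\Z,
\end{equation}
where $|i-j|$ is the distance on the circle.

\begin{conjecture}\label{conj}
Let $\xi$ be as in Theorem \ref{thm:TV}. The matrices \eqref{eq:band} obey the circular law whenever $W=W_n\to\infty$.
\end{conjecture}

We refer to \cite{JJLO,Tik,Han25,Han26} for discussions of this problem. Bandwidths proportional to $n$ belong to the theory of Cook, Hachem, Najim and Renfrew \cite{CHNR}. Jain, Jana, Luh and O'Rourke \cite{JJLO} reached $W\ge n^{32/33}\log n$ for a block tridiagonal variant of \eqref{eq:band}. For entries with a bounded density, Tikhomirov \cite{Tik} treated \eqref{eq:band} with $W\ge n^{33/34}$, and Han \cite{Han25} lowered the exponent to any number above $1/2$. Han \cite{Han26} then reached slowly growing bandwidths for such entries, using transfer matrices to compare a long band with short ones. Most recently, Han and Song \cite{HS} proved the circular law for every doubly stochastic variance profile whose largest entry tends to zero, under a Dini-type condition on the concentration function of $\xi$.

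Much less is known when $\xi$ has atoms, and Example \ref{ex} below shows that the conclusion of \cite{HS} is then false. As far as we know, the best result for discrete entries is that of \cite{Han26}, which concerns the block tridiagonal model with real subgaussian entries and $W/\log n\to\infty$.

The difficulty is to bound $|\det(\BX_n-z\BI)|$ from below. In their work on random block matrices, Nguyen and O'Rourke \cite{NO} view a determinant as a multilinear form in a bounded number of rows, with minors of the other rows as coefficients. They bound its concentration one row at a time, uniformly over the terms of lower order. We use the same idea, with a number of rows that may be proportional to $n$.

\section{Universality of random band matrices}

In this paper we prove Conjecture \ref{conj}, in a setting that also covers more general variance profiles.

\subsection{Random band matrices}
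Let $\T:=(\Z/n\Z)^d$, and let $|i-j|$ be the periodic $\ell^\infty$ distance on $\T$.

\begin{definition}[Band matrices; Condition {\bf B0}]\label{def:B0}
Fix $d\ge1$, $\kappa\in(0,1)$, and a complex random variable $\xi$ with mean zero and unit variance. Let $W=W_n\le n$ be integers tending to infinity. Let $\BX_n=(\sqrt{s_{ij}}\,\xi_{ij})_{i,j\in\T}$, where the $\xi_{ij}$ are iid copies of $\xi$ and the $s_{ij}\ge0$ are deterministic. We say that $\{\BX_n\}$ satisfies condition {\bf B0} if
\begin{enumerate}[(i)]
\item $s_{ij}=s_{ji}$ and $\sum_js_{ij}=1$;
\item $s_{ij}\le\kappa^{-1}W^{-d}$ for all $i,j$, and $s_{ij}=0$ when $|i-j|>W$;
\item $s_{ij}\ge\kappa W^{-d}$ when $|i-j|\le\kappa W$.
\end{enumerate}
For $d=1$, the profile is \emph{flat} if $s_{ij}>0$ implies $s_{i'j'}\ge\kappa/W$ for all $i',j'$ on a shortest arc joining $i$ and $j$.
\end{definition}

Both \eqref{eq:band} and the periodic block tridiagonal model satisfy {\bf B0} and are flat. Our main result therefore contains Conjecture \ref{conj}.

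\begin{theorem}[Universality for all growing bandwidths]\label{thm:main}
If $\{\BX_n\}$ satisfies condition {\bf B0} with $d=1$ and a flat profile, then it obeys the circular law.
\end{theorem}

Without flatness, or in higher dimensions, we need a mild lower bound on $W$.

\begin{theorem}[Universality in any dimension]\label{thm:dim}
Let $\{\BX_n\}$ satisfy condition {\bf B0}. If $W^d/\log^2n\to\infty$, or if $d=1$ and $W/(\log\log n)^2\to\infty$, then $\{\BX_n\}$ obeys the circular law.
\end{theorem}

We do not know whether these growth conditions can be dropped. We also make no claim about almost sure convergence. The next example shows that Theorem \ref{thm:main} cannot be extended to all doubly stochastic band profiles.

\begin{example}\label{ex}
Suppose $\P(\xi=a)=\alpha>0$. Let $n=Lw$, and divide the circle into $L$ consecutive blocks of $w$ sites. Put $s_{ij}=1/w$ if the block of $j$ follows the block of $i$, and $s_{ij}=0$ otherwise. If $w\to\infty$ and $w^2=o(\log n)$, then $L\alpha^{w^2}\to\infty$. So with probability $1-o(1)$, one of the $L$ random blocks of $\BX_n$ is constant and has rank at most one. In that case the block diagonal matrix $\BX_n^L$ has rank at most $L=o(n)$. Hence $\mu_{\BX_n}$ converges to $\delta_0$.
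\end{example}

\subsection{Determinant bound}
Both theorems rest on the following estimate. Its essential feature is that nothing is assumed about the size of the deterministic part.

\begin{theorem}[Determinant bound]\label{thm:det}
Let $\xi$ be a non-constant complex random variable and let $\kappa\in(0,1)$. There are $C,c>0$ such that the following holds. Let $I_1,\dots,I_h$ be disjoint sets of rows and $J_1,\dots,J_h$ disjoint sets of columns of a square matrix $\BM$, with $|I_\alpha|=|J_\alpha|\ge m$. Put $N:=\sum_\alpha|I_\alpha|$. Suppose that
$$\BM_{ij}=b_{ij}\xi_{ij}+k_{ij}\qquad\text{for }(i,j)\in\bigcup_\alpha I_\alpha\times J_\alpha,$$
where the $\xi_{ij}$ are iid copies of $\xi$ and $0<b\le b_{ij}\le b/\kappa$. Suppose that the $b_{ij}$, the $k_{ij}$ and all other entries of $\BM$ are deterministic. Let $\BM'$ be obtained by deleting the rows in $\bigcup I_\alpha$ and the columns in $\bigcup J_\alpha$. Then
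$$\P\big(|\det\BM|<(cb\sqrt m)^N|\det\BM'|\big)\le CNe^{-c\sqrt m}.$$
\end{theorem}

\subsection{Overview}
Theorem \ref{thm:det} is proved in Section \ref{sec:forms}. Section \ref{sec:approach} reduces the circular law to a lower bound for determinants and describes the strategy. We establish this bound for boxes of side $O(W)$ in Section \ref{sec:box}. Sections \ref{sec:dim} and \ref{sec:main} contain the proofs of Theorems \ref{thm:dim} and \ref{thm:main}. Two standard facts about singular values are verified in the appendix.

\subsection{Notation}
Asymptotic notation refers to $n\to\infty$, and $n$ is always taken large. All asymptotic statements may be read along a subsequence. The constants $C,c>0$ may change from line to line. They depend only on $d$, $\kappa$, the law of $\xi$, and the radius $R_0$ fixed in Section \ref{sec:approach}.

We write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values, $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. An empty determinant equals $1$. An \emph{arc} is a set of consecutive points of $\Z/n\Z$, and its length is its cardinality. A \emph{box} is a product of $d$ arcs.

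\section{Concentration of multi-affine forms: proof of Theorem \ref{thm:det}}\label{sec:forms}

\subsection{A comparison inequality}
A polynomial $P(\Bx_1,\dots,\Bx_N)$ is \emph{multi-affine} if it is affine in each of the vectors $\Bx_i$. Let $P^{\rm top}$ be the sum of those monomials of $P$ that involve all $N$ vectors.

Let $\xi'$ be an independent copy of $\xi$, and fix $a_0>0$ such that $4\rho:=\P(|\xi-\xi'|\ge a_0)>0$. Let $\zeta$ take each of the values $\pm1$ with probability $\rho/2$, and the value $0$ otherwise.

\begin{theorem}[Comparison for multi-affine forms]\label{thm:compare}
Let $P$ be multi-affine with complex coefficients. Let $\Bx_i=(b_{ij}\xi_{ij})_j$ and $\By_i=(b_{ij}\zeta_{ij})_j$, where the $b_{ij}$ are constants and the $\xi_{ij}$, $\zeta_{ij}$ are iid copies of $\xi$, $\zeta$ respectively. Then for all $t>0$,
$$\E\exp\big(-|P(\Bx_1,\dots,\Bx_N)|^2/t^2\big)\le\E\exp\big(-a_0^{2N}|P^{\rm top}(\By_1,\dots,\By_N)|^2/t^2\big).$$
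\end{theorem}

The comparison with a lazy variable goes back to Hal\'asz \cite{Hal} and to Kahn, Koml\'os and Szemer\'edi \cite{KKS}. Hunter, Kwan and Sauermann \cite{HKS} use a related comparison recursively for permanents. Over finite fields, the removal of lower-order terms by positivity appears in Lovett \cite{Lov}. The step that selects a single value of $\xi-\xi'$ is in the spirit of \cite[Appendix A]{NO}.

\begin{proof}(of Theorem \ref{thm:compare})
Write $\chi(u):=\exp(\sqrt{-1}\Re u)$. Let $w$ have the law of $\xi-\xi'$ conditioned on $|\xi-\xi'|\ge a_0$. We use the inequality $x\le e^{-(1-x^2)/2}$, then Jensen's inequality, and then $e^{-y}\le1-y/2$ for $0\le y\le1$. For any complex numbers $u_0,u_1,\dots$, this gives
\begin{align*}
\Big|\E\chi\Big(u_0+\sum_{j\ge1}u_j\xi_j\Big)\Big|
&\le\exp\Big(-2\rho\,\E_w\sum_{j\ge1}\big(1-\cos\Re(u_jw)\big)\Big)\\
&\le\E_w\prod_{j\ge1}\Big(1-\rho\big(1-\cos\Re(u_jw)\big)\Big)
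=\E\chi\Big(w\sum_{j\ge1}u_j\zeta_j\Big).
\end{align*}
Note that $u_0$ has disappeared.

Fix $\theta\in\C$, and let $P_1$ be the sum of the monomials of $P$ that involve $\Bx_1$. Conditioning on $\Bx_2,\dots,\Bx_N$, we obtain
$$|\E\chi(\theta P)|\le\E\chi\big(\theta w_1P_1(\By_1,\Bx_2,\dots,\Bx_N)\big),$$
where $w_1$ is an independent copy of $w$. The right side is nonnegative, so it equals its absolute value. We may therefore repeat the argument with $\Bx_2$, conditioning on all other variables, and so on. After $N$ steps,
$$|\E\chi(\theta P)|\le\E\chi\big(\theta w_1\cdots w_NP^{\rm top}(\By_1,\dots,\By_N)\big).$$
Now average over a complex Gaussian $\theta$ with $\E_\theta\chi(\theta u)=e^{-|u|^2/t^2}$, and use $|w_i|\ge a_0$.
\end{proof}

\subsection{Dense blocks}
We need the following bound on the least singular value.

\begin{theorem}[Livshyts--Tikhomirov--Vershynin, \cite{LTV}]\label{thm:LTV}
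Let $\BA$ be an $m\times m$ matrix with independent real entries. Suppose that $\E\|\BA\|_2^2\le Km^2$ and $\sup_u\P(|\BA_{ij}-u|<1)\le\beta<1$ for all $i,j$. Then for all $\eps\ge0$,
$$\P(\sigma_m(\BA)\le\eps/\sqrt m)\le C\eps+2e^{-cm},$$
where $C,c>0$ depend only on $K$ and $\beta$.
\end{theorem}

\begin{lemma}\label{lem:dense}
Let $\BY=(b_{ij}\zeta_{ij})$ be $m\times m$, with $1\le b_{ij}\le1/\kappa$. Then $|\det\BY|\ge(c_0\sqrt m)^m$ with probability at least $1-Ce^{-c\sqrt m}$, where $c_0>0$ depends only on $\rho$ and $\kappa$.
\end{lemma}

\begin{proof}(of Lemma \ref{lem:dense})
We have $|\det\BY|=\prod_{j=1}^mD_j$, where $D_j$ is the distance from row $m-j+1$ to the span of the preceding rows.

Condition on the preceding rows, and let $\Pi$ be the orthogonal projection onto a $j$-dimensional subspace perpendicular to them. The squared length of the projected row is a quadratic form in the $\zeta$'s. Its mean is at least $\rho j$, and its matrix has rank $j$ and norm at most $\kappa^{-2}$. By the Hanson--Wright inequality \cite{RV}, $\P(D_j^2<\rho j/2)\le2e^{-cj}$. We use this for $j\ge\sqrt m$.

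For $j<\sqrt m$ we use $D_j\ge\sigma_m(\BY)$. Theorem \ref{thm:LTV}, applied to $3\BY$, gives $\sigma_m(\BY)\ge e^{-\sqrt m}/(3\sqrt m)$ with probability at least $1-Ce^{-c\sqrt m}$. Multiplying the bounds and using $m!\ge(m/e)^m$ proves the lemma.
\end{proof}

\begin{proof}(of Theorem \ref{thm:det})
We may assume $\det\BM'\ne0$. For $i\in I_\alpha$ put $\Bx_i:=(b_{ij}\xi_{ij})_{j\in J_\alpha}$. Then $P:=\det\BM$ is multi-affine in these $N$ vectors. In a monomial that involves all of them, the rows in $I_\alpha$ use up the columns in $J_\alpha$. Hence
$$P^{\rm top}(\By)=\pm\det\BM'\prod_\alpha\det(b_{ij}\zeta_{ij})_{i\in I_\alpha,\,j\in J_\alpha}.$$
By Lemma \ref{lem:dense}, this has modulus at least $T:=(c_0b\sqrt m)^N|\det\BM'|$ outside an event of probability $CNe^{-c\sqrt m}$. Theorem \ref{thm:compare} with $t=(a_0/2)^NT$ now gives
$$\P(|P|\le t)\le e\,\E e^{-|P|^2/t^2}\le e\big(CNe^{-c\sqrt m}+e^{-4^N}\big).$$
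Since $N\ge m$, the proof is complete.
\end{proof}

\section{The logarithmic potential: the approach to Theorems \ref{thm:main} and \ref{thm:dim}}\label{sec:approach}

From now on $\BX=\BX_n$ satisfies condition {\bf B0}. Fix $R_0\ge1$, and let $z$ be uniformly distributed on the disk $\{|z|\le R_0\}$, independently of $\BX$. \emph{Probabilities and expectations include $z$ unless we condition on it.}

For $\Lambda,\Lambda'\subset\T$, let $\BX_{\Lambda,\Lambda'}$ be the submatrix with rows $\Lambda$ and columns $\Lambda'$. Put $\BX_\Lambda:=\BX_{\Lambda,\Lambda}$ and $\BM_\Lambda:=\BX_\Lambda-z\BI$. Almost surely, every $\BM_\Lambda$ is invertible. The logarithmic potential of the circular law is
$$U(z):=\begin{cases}(|z|^2-1)/2,&|z|\le1,\\ \log|z|,&|z|>1.\end{cases}$$
We define
$$F(\Lambda):=\log|\det\BM_\Lambda|,\qquad\Delta(\Lambda):=\max\{|\Lambda|U(z)-F(\Lambda),\,0\},$$
and call $\Delta(\Lambda)$ the \emph{deficit} of $\Lambda$. For sets at mutual distance greater than $W$, the function $F$ is additive and $\Delta$ is subadditive.

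\subsection{Reduction to the deficit}
Let $\nu_z$ be the limiting singular value distribution of a normalized complex Ginibre matrix minus $z\BI$. It is compactly supported, locally uniformly in $z$, and $\int\log x\,d\nu_z(x)=U(z)$; see \cite{Bai,BC}. For $0<\eta\le1$, put
$$F_\eta(\Lambda):=\frac12\sum_i\log(\sigma_i(\BM_\Lambda)^2+\eta^2),\qquad U_\eta(z):=\frac12\int\log(x^2+\eta^2)\,d\nu_z(x).$$
Then $U_\eta$ decreases to $U$ as $\eta\to0$. Finally, let
$$\leak(\Lambda):=\frac1{|\Lambda|}\sum_{i\in\Lambda,\ j\notin\Lambda}s_{ij}.$$

\begin{lemma}\label{lem:sing}
Fix $\eta\in(0,1]$, and let $\Lambda=\Lambda_n\subset\T$ be deterministic and nonempty.
\begin{enumerate}[(i)]
\item If $\leak(\Lambda)\to0$, then $\E\big|F_\eta(\Lambda)/|\Lambda|-U_\eta(z)\big|\to0$.
\item If $|\Lambda|=O(W^d)$, then $\displaystyle\limsup_{n\to\infty}\E\frac1{|\Lambda|}\sum_i\frac{\eta}{\sigma_i(\BM_\Lambda)^2+\eta^2}\le1$.
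\end{enumerate}
\end{lemma}

The proof is given in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:reduce}
If $\E\Delta(\T)=o(n^d)$ for every $R_0$, then $\{\BX_n\}$ obeys the circular law.
\end{lemma}

\begin{proof}(of Lemma \ref{lem:reduce})
We have $F\le F_\eta$ and $\leak(\T)=0$. Applying Lemma \ref{lem:sing}(i) and letting $\eta\to0$, we see that the positive part of $n^{-d}F(\T)-U(z)$ tends to zero in $L^1$. The negative part does so by assumption. For smooth $\varphi$ supported in $\{|z|<R_0\}$, the integral of $\varphi$ against $\mu_{\BX}$ differs from its integral against the circular law by
$$\frac1{2\pi}\int\nabla^2\varphi(z)\,\big(n^{-d}F(\T)-U(z)\big)\,d^2z.$$
This tends to zero in probability.
\end{proof}

The next lemma limits the damage done by an event of small probability.

\begin{lemma}\label{lem:apriori}
Let $\Omega\subset\T$ be deterministic. Let $\Lambda\subset\Omega$ depend on $\BX$ in any way, but not on $z$. Then $\E\Delta(\Lambda)^2\le C|\Omega|^2$. In particular, $\E[\Delta(\Lambda)\mathbf 1_{\mathcal E}]\le C|\Omega|\sqrt{\P(\mathcal E)}$ for every event $\mathcal E$.
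\end{lemma}

\begin{proof}(of Lemma \ref{lem:apriori})
For all $\lambda\in\C$ we have $\E_z\log^2|\lambda-z|\le C(1+|\lambda|^2)$. The eigenvalues of $\BX_\Lambda$ satisfy $\sum|\lambda_i|^2\le\|\BX_\Omega\|_2^2$. So the Cauchy--Schwarz inequality gives $\E_zF(\Lambda)^2\le C|\Omega|(|\Omega|+\|\BX_\Omega\|_2^2)$. It remains to note that $\E\|\BX_\Omega\|_2^2\le|\Omega|$ and $|U(z)|\le C$.
\end{proof}

\subsection{Gluing}
A \emph{cell} is a box whose sides have lengths between $\kappa W/8$ and $\kappa W/4$. Any box with sides of length at least $W$ can be partitioned into a grid of cells. If $i$ and $j$ lie in the same cell, or in two cells sharing a face, then $s_{ij}\ge\kappa W^{-d}$.

\begin{lemma}[Gluing]\label{lem:glue}
Let $\Sigma\subset\Lambda\subset\Omega$, where $\Sigma$ is a disjoint union of cells, and $\Omega$ and $|\Sigma|$ are deterministic. Suppose that $\Lambda$ and $\Sigma$ are deterministic, or are functions of a fixed collection of entries of $\BX$ none of which has an index in $\Sigma$. Then
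$$\E\Delta(\Lambda)\le\E\Delta(\Lambda\setminus\Sigma)+C|\Sigma|+C|\Omega||\Sigma|^{1/2}e^{-cW^{d/2}}.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lem:glue})
Condition on $z$ and on the given collection of entries. Then condition on every entry whose two indices do not lie in a common cell of $\Sigma$. Apply Theorem \ref{thm:det} to $\BM_\Lambda$, with $I_\alpha=J_\alpha$ running over the cells. Here $m\ge cW^d$ and $b\sqrt m\ge c$. We obtain $F(\Lambda)\ge F(\Lambda\setminus\Sigma)-C|\Sigma|$ outside an event of probability $C|\Sigma|e^{-cW^{d/2}}$. On that event we use Lemma \ref{lem:apriori}.
\end{proof}

\subsection{The three steps}
We bound the deficit on successively larger scales. The starting point is the following result.

\begin{theorem}[Step 1]\label{thm:box}
For every $\eps>0$ there is $\gamma>0$ with the following property. Let $R\ge1$ be fixed, and let $\Lambda=\Lambda_n$ be boxes with side lengths in $[W,RW]$ and $\leak(\Lambda)\le\gamma$. Then $\limsup\E\Delta(\Lambda)/|\Lambda|\le\eps$.
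\end{theorem}

It is important that $\gamma$ does not depend on $R$. In Step 2 we join such boxes by Lemma \ref{lem:glue}. For $d=1$ this reaches lengths $\exp(\exp(o(\sqrt W)))$. Arcs that long contain rare stretches on which all the $\xi_{ij}$ are nearly equal, and the inverse matrix decays exponentially across such a stretch. In Step 3 we use these stretches to cut an arbitrarily long band into pieces covered by Step 2.

\section{Determinants of band matrices: proof of Theorem \ref{thm:box}}\label{sec:box}

We set aside a small reserve of rows and columns, and find a large minor in what remains. The reserve is then used to complete this minor by Theorem \ref{thm:det}. The parameters are chosen in the following order: first $\eta$, then $\delta$ and $\gamma$, and finally $\tau<\min\{\eta,1/2\}$. The constants $C,c$ do not depend on them or on $R$.

\subsection{The reserve}
Partition $\Lambda$ into a grid of cells. List them as $Q_1,\dots,Q_h$ so that consecutive cells share a face. Put $k:=\lfloor\delta W^d\rfloor$. Choose $6k$ sites in each cell, and let $T$ be the set of chosen sites. For small $\delta$ we have $|T|\le C\delta|\Lambda|\le|\Lambda|/2$.

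Let $\Lambda':=\Lambda\setminus T$ and $N':=|\Lambda'|$. Then $\leak(\Lambda')\le2\gamma+C\delta$. By Lemma \ref{lem:sing}(i) and a diagonal argument, once $\eta$ is given we can take $\gamma$ and $\delta$ so small, independently of $R$, that
\begin{equation}\label{eq:Feta}
\limsup\E|F_\eta(\Lambda')/N'-U_\eta(z)|\le\eta.
\end{equation}

\subsection{A large minor}
Let $\sigma_i$ be the singular values of $\BM_{\Lambda'}$, and put $Y:=\sum_i\tau^2/(\sigma_i^2+\tau^2)$. We have
$$F_\eta(\Lambda')-F_\tau(\Lambda')=\int_\tau^\eta\sum_i\frac{u}{\sigma_i^2+u^2}\,du.$$
Lemma \ref{lem:sing}(ii) and Fatou's lemma therefore give
\begin{equation}\label{eq:Ftau}
\limsup\E\frac{F_\eta(\Lambda')-F_\tau(\Lambda')}{N'}\le\eta,\qquad\limsup\frac{\E Y}{N'}\le\tau.
\end{equation}
Let $k'$ be the number of $\sigma_i$ that are at most $\tau$. Since $k'\le2Y$, the event $k'>k$ has probability at most $CR^d\tau/\delta+o(1)$. Assume that $k'\le k$. A term by term comparison shows that
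$$\sum_{\sigma_i>\tau}\log\sigma_i\ge F_\tau(\Lambda')-Y.$$
By the Cauchy--Binet formula, the squared moduli of the minors of order $N'-k'$ sum to at least $\prod_{\sigma_i>\tau}\sigma_i^2$. There are $\binom{N'}{k'}^2$ such minors. So we can choose a set $I$ of $k'$ rows and a set $J$ of $k'$ columns, as functions of $\BM_{\Lambda'}$, whose deletion leaves a matrix $\BM'$ with
\begin{equation}\label{eq:minor}
\log|\det\BM'|\ge F_\tau(\Lambda')-Y-C\delta\log(1/\delta)|\Lambda|.
\end{equation}

\subsection{Completing the minor}
The matrix $\BM'$ is obtained from $\BM_\Lambda$ by deleting the rows $T\cup I$ and the columns $T\cup J$. We must arrange these into square blocks that lie inside the band. The blocks must also avoid $I\times J$, whose entries have already been exposed.

We list the rows and the columns cell by cell. For the rows, we first list $I\cap Q_\alpha$ and then $T\cap Q_\alpha$. For the columns, we list $3k$ elements of $T\cap Q_\alpha$, then $J\cap Q_\alpha$, and then the other $3k$ elements of $T\cap Q_\alpha$. These lists have two properties:
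\begin{itemize}
\item an element of $Q_\alpha$ has position in $[6k(\alpha-1)+1,\ 6k\alpha+k]$;
\item modulo $6k$, the elements of $I$ have positions in $[1,k]$, and those of $J$ have positions in $[3k+1,4k]$.
\end{itemize}
Cut the set of positions into intervals of lengths between $k$ and $2k$. Each interval defines a square block. A row and a column of the same block lie in equal or consecutive cells, and at least one of them belongs to $T$. Thus all entries of the blocks have variance at least $\kappa W^{-d}$, and they are independent of $\BM_{\Lambda'}$.

Condition on $\BM_{\Lambda'}$ and $z$, and then on all other entries outside the blocks. Apply Theorem \ref{thm:det} with $m=k$, $N\le2|T|$ and $b\sqrt m\ge c\sqrt\delta$. With probability $1-o(1)$,
$$F(\Lambda)\ge\log|\det\BM'|-C\delta\log(1/\delta)|\Lambda|.$$
We combine this with \eqref{eq:Feta}, \eqref{eq:Ftau}, \eqref{eq:minor} and $U_\eta\ge U$, and use Lemma \ref{lem:apriori} on the exceptional events. This yields
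$$\limsup\frac{\E\Delta(\Lambda)}{|\Lambda|}\le2\eta+\tau+C\delta\log(1/\delta)+C\sqrt{R^d\tau/\delta}.$$
Let $\tau\to0$. Since $\eta$ and $\delta$ can be taken arbitrarily small, the theorem follows.\qed

\section{Universality in any dimension: proof of Theorem \ref{thm:dim}}\label{sec:dim}

By Lemma \ref{lem:reduce}, it suffices to show that $\E\Delta(\T)=o(n^d)$. Passing to subsequences, we may assume that $n/W$ is bounded or tends to infinity. In the first case Theorem \ref{thm:box} applies to $\Lambda=\T$. So assume that $n/W\to\infty$.

\subsection{The case $W^d/\log^2n\to\infty$}
Fix a large integer $R$. Partition the circle into arcs that are alternately long and short. The long arcs have lengths in $[RW,3RW]$, and the short arcs have length $W$.

The products of $d$ long arcs are boxes at mutual distance greater than $W$, each with leak at most $2d/R$. The complement $\Sigma$ of their union is a disjoint union of cells, and $|\Sigma|\le dn^d/R$. Given $\eps>0$, take $R$ so large that Theorem \ref{thm:box} applies to these boxes. Lemma \ref{lem:glue} then gives
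$$n^{-d}\,\E\Delta(\T)\le\eps+o(1)+C/R+Cn^{d/2}e^{-cW^{d/2}}.$$
The last term tends to zero, and this case follows.

\subsection{The case $d=1$}
Here we double the length repeatedly, making only one cut each time.

\begin{theorem}[Step 2]\label{thm:arc}
Let $d=1$, and let $\Lambda=\Lambda_n$ be deterministic arcs with $|\Lambda|\le n-W$, $|\Lambda|/W\to\infty$ and $\log\log|\Lambda|=o(\sqrt W)$. Then $\E\Delta(\Lambda)=o(|\Lambda|)$.
\end{theorem}

\begin{proof}(of Theorem \ref{thm:arc})
Fix a large integer $R$. Let $\phi(\ell)$ be the maximum of $\E\Delta(\Lambda')/|\Lambda'|$ over arcs $\Lambda'$ with $RW\le|\Lambda'|\le\min\{\ell,n-W\}$.

Suppose that $3RW\le\ell<|\Lambda'|\le\min\{2\ell,n-W\}$. Removing $W$ sites from the middle of $\Lambda'$ leaves two arcs at distance greater than $W$, with lengths in $[RW,\ell]$. By Lemma \ref{lem:glue},
$$\phi(2\ell)\le\phi(\ell)+CW/\ell+Ce^{-c\sqrt W}.$$
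Summing over dyadic scales, we get
$$\phi(|\Lambda|)\le\phi(3RW)+C/R+Ce^{-c\sqrt W}\log|\Lambda|.$$
The last term is $o(1)$. By Theorem \ref{thm:box}, $\limsup_n\phi(3RW)$ tends to zero as $R\to\infty$.
\end{proof}

If $W/(\log\log n)^2\to\infty$, we apply Lemma \ref{lem:glue} to $\T$, with $\Sigma$ an arc of length $W$. Theorem \ref{thm:arc} applies to the remaining arc. This completes the proof of Theorem \ref{thm:dim}.\qed

\section{Universality for all growing bandwidths: proof of Theorem \ref{thm:main}}\label{sec:main}

Let $d=1$ and let the profile be flat. By Theorem \ref{thm:dim} and passage to subsequences, we may assume that
$$n>\exp(W^{10}).$$
A single cut in Lemma \ref{lem:glue} fails with a probability that depends only on $W$, which is too large once there are very many scales. We will instead produce many possible cuts and show that they are unlikely to fail all at once. This use of rare contracting stretches was suggested by Gou\"ezel's pivoting method for random walks \cite{Gou}.

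\subsection{Insulators}
Since $\P(|\xi|\le2)\ge3/4$, there is $a=a_W\in\C$ with $|a|\le2$ and
$$\P(|\xi-a|\le W^{-2})\ge cW^{-4}.$$
An arc $\Gamma$ of length $W^6$ is an \emph{insulator} if $|\xi_{ij}-a|\le W^{-2}$ for all $i,j\in\Gamma$ with $s_{ij}>0$. This is a condition on at most $3W^7$ entries, so it holds with probability at least $\exp(-W^8)$.

We call $z$ \emph{regular} if $\dist(z,a\R)\ge W^{-1/2}$. This holds with probability $1-O(W^{-1/2})$. Let $\Gamma^-$ and $\Gamma^+$ denote the first and the last $W$ sites of $\Gamma$.

\begin{lemma}\label{lem:ins}
Let $z$ be regular, let $\Gamma$ be an insulator, and put $\BG:=\BM_\Gamma^{-1}$. Then
$$\|\BM_\Gamma\|\le C\sqrt W,\qquad\|\BG\|\le2\sqrt W,\qquad\|\BG_{\Gamma^-,\Gamma^+}\|+\|\BG_{\Gamma^+,\Gamma^-}\|\le e^{-cW^3}.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lem:ins})
The matrix $\BX_\Gamma$ is within $CW^{-3/2}$ in norm of $a(\sqrt{s_{ij}})_{i,j\in\Gamma}$. The latter is a normal matrix of norm at most $C\sqrt W$, with spectrum in $a\R$. This gives the first two bounds.

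The third is the usual decay of inverses of band matrices; compare \cite{DMS}. With $v:=\|\BM_\Gamma\|^2$, we have
$$\BG=v^{-1}\sum_{k\ge0}\BM_\Gamma^*(\BI-v^{-1}\BM_\Gamma\BM_\Gamma^*)^k.$$
The $k$-th term has norm at most $2\sqrt W(1-cW^{-2})^k$, and its entries vanish at distance more than $(2k+1)W$ from the diagonal. So only the terms with $k\ge W^5/3$ contribute to the two corner blocks.
\end{proof}

Suppose that an arc $A$ is adjacent to $\Gamma$, on either side, and that $|A\cup\Gamma|\le n-W$. Define
$$\BP_A:=\BX_{\Gamma,A}\,(\BM_{A\cup\Gamma}^{-1})_{A,A}\,\BX_{A,\Gamma}.$$
We say that $A$ is \emph{good for $\Gamma$} if $\|\BP_A\|\le e^{3W^2}$. This depends only on $\BM_{A\cup\Gamma}$.

\begin{lemma}[Splitting]\label{lem:split}
Let $A,\Gamma,B$ be consecutive arcs whose union $\Lambda$ has length at most $n-W$. Suppose that $z$ is regular, that $\Gamma$ is an insulator, and that $A$ and $B$ are good for $\Gamma$. Then
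$$\Delta(\Lambda)\le\Delta(A\cup\Gamma)+\Delta(\Gamma\cup B)+W^7.$$
\end{lemma}

\begin{proof}(of Lemma \ref{lem:split})
Since $\BX_{A,B}$ and $\BX_{B,A}$ vanish, the Schur complement of $\BM_\Gamma$ in $\BM_\Lambda$ is
$$\begin{pmatrix}\BS_A&-\BX_{A,\Gamma}\BG\BX_{\Gamma,B}\\-\BX_{B,\Gamma}\BG\BX_{\Gamma,A}&\BS_B\end{pmatrix}.$$
Here $\det\BS_A=\det\BM_{A\cup\Gamma}/\det\BM_\Gamma$ and $\BS_A^{-1}=(\BM_{A\cup\Gamma}^{-1})_{A,A}$, and likewise for $B$. It follows that
$$\det\BM_\Lambda\,\det\BM_\Gamma=\det\BM_{A\cup\Gamma}\,\det\BM_{\Gamma\cup B}\,\det(\BI-\BP_A\BG\BP_B\BG).$$
The matrix $\BP_A$ is supported on $\Gamma^-\times\Gamma^-$, and $\BP_B$ on $\Gamma^+\times\Gamma^+$. By Lemma \ref{lem:ins}, the last factor is the determinant of a $W\times W$ matrix within $e^{6W^2-2cW^3}\le1/2$ of the identity. Its modulus is therefore at least $2^{-W}$. Finally, $F(\Gamma)-|\Gamma|U(z)+W\le CW^6\log W\le W^7$.
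\end{proof}

\subsection{Most arcs are good}
We next show that $A$ is likely to be good, whatever happens far from $\Gamma$. This is the only place where flatness is used. We begin with a variant of Odlyzko's argument \cite{Odl}.

\begin{lemma}\label{lem:corank}
Let $Q$ be a set of $m\le W$ sites with $s_{ij}\ge\kappa/W$ for all $i,j\in Q$, and let $\BK$ be any deterministic $m\times m$ matrix. The probability that $\BX_Q+\BK$ has $r$ or more singular values in $[0,W^{-2}]$ is at most $2^We^{-cr^2}$.
\end{lemma}

\begin{proof}(of Lemma \ref{lem:corank})
Every $r$-dimensional subspace of $\C^m$ has a basis that restricts to the standard basis on some $r$ coordinates and has all entries of modulus at most $1$. To see this, choose a minor of maximal modulus and use Cramer's rule.

Put $\BY:=\BX_Q+\BK$, and apply this fact to the span of $r$ left singular vectors with small singular values. We obtain a set $I$ of $r$ rows, each within $W^{-2}\sqrt m$ of the span of the rows outside $I$. There are at most $2^W$ choices for $I$.

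Fix $I$ and condition on the other rows. Apply the same fact to an $r$-dimensional subspace of their kernel. We obtain a set $J$ of $r$ coordinates and vectors $v_j$, $j\in J$. The event in question forces $|(\BY v_j)_i|\le W^{-1}$ for all $(i,j)\in I\times J$. But $(\BY v_j)_i-\sqrt{s_{ij}}\,\xi_{ij}$ involves no entry in $I\times J$. So, given the remaining entries, these $r^2$ events are independent. Each has probability at most $\sup_u\P(|\xi-u|\le CW^{-1/2})\le e^{-c}$.
\end{proof}

The next proof shows that a dense discrete block is well invertible after any shift with few large singular values. Jain, Sah and Sawhney \cite{JSS} proved sharper bounds of this kind for real iid matrices. The crude bound needed here follows from Theorem \ref{thm:det}.

\begin{lemma}\label{lem:good}
Let $A$ and $\Gamma$ be adjacent arcs with $|A|\ge3W$, $|\Gamma|=W^6$ and $|A\cup\Gamma|\le n-W$. Let $A_0$ consist of the $2W$ sites of $A$ closest to $\Gamma$. Condition on $z$ and on all entries with no index in $A_0$. Almost surely, if $z$ is regular and $\Gamma$ is an insulator, then $A$ is good for $\Gamma$ with conditional probability at least $1-C/W$.
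\end{lemma}

\begin{proof}(of Lemma \ref{lem:good})
Let $Q$ be the set of $i\in A$ with $s_{ij}>0$ for some $j\in\Gamma$, and put $A':=A\setminus Q$. Let $Q'$ be the set of $i\in A'$ with $s_{ij}>0$ for some $j\in Q$. By flatness, $Q$ and $Q'$ are arcs inside $A_0$ of length at most $W$, and $s_{ij}\ge\kappa/W$ on $Q\times Q$ and on $Q'\times Q'$. Moreover, $m:=|Q|\ge\kappa W/2$. Put $r:=\lfloor\kappa W/4\rfloor$.

The rows and columns of $\BX$ indexed by $Q$ have expected squared Hilbert--Schmidt norm at most $2W$. So with probability $1-O(1/W)$,
\begin{equation}\label{eq:norms}
\max\{\|\BX_{Q,\T}\|,\|\BX_{\T,Q}\|\}\le W.
\end{equation}
By the Schur complement formula, $\BG':=(\BM_{A'}^{-1})_{Q',Q'}$ equals $(\BX_{Q'}+\BK')^{-1}$, where $\BK'$ does not depend on $\BX_{Q'}$. By Lemma \ref{lem:corank}, with probability $1-O(1/W)$ fewer than $r$ singular values of $\BG'$ exceed $W^2$.

Since $\BX_{A',\Gamma}$ and $\BX_{\Gamma,A'}$ vanish, we also have $(\BM_{A\cup\Gamma}^{-1})_{Q,Q}=(\BX_Q+\BK)^{-1}$, where
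$$\BK:=-z\BI-\BX_{Q,\Gamma}\BG\BX_{\Gamma,Q}-\BX_{Q,Q'}\BG'\BX_{Q',Q}$$
does not depend on $\BX_Q$. Let $t_1\ge t_2\ge\cdots$ be the singular values of $\BK$, and let $r'$ be the number of them that exceed $4^W$. On the two events above, $t_r\le CW^4$, and hence $r'<r$.

Now condition on every entry outside $Q\times Q$, and suppose that $r'<r$. By the Cauchy--Binet formula, some $r'\times r'$ submatrix $\BK_{I,J}$ satisfies
$$|\det\BK_{I,J}|\ge2^{-m}t_1\cdots t_{r'}.$$
If $r'\ge1$, its least singular value is at least $2^{-m}t_{r'}\ge2^W$. Under \eqref{eq:norms}, we therefore have
$$|\det(\BX_Q+\BK)_{I,J}|\ge4^{-m}t_1\cdots t_{r'}.$$
Apply Theorem \ref{thm:det} with the single block $(Q\setminus I)\times(Q\setminus J)$, whose order is at least $\kappa W/4$. Outside a further event of probability $O(1/W)$, we get
$$|\det(\BX_Q+\BK)|\ge c^mt_1\cdots t_{r'}.$$
On the other hand, under \eqref{eq:norms} the $i$-th singular value of $\BX_Q+\BK$ is at most $2t_i$ for $i\le r'$, and at most $2\cdot4^W$ for $i>r'$. Dividing, we find that
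$$\|(\BX_Q+\BK)^{-1}\|\le(C4^W)^m\le e^{2W^2}.$$
Since $\BP_A=\BX_{\Gamma,Q}(\BX_Q+\BK)^{-1}\BX_{Q,\Gamma}$, the lemma follows from \eqref{eq:norms}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Put $\ell_0:=\lceil\exp(W^9)\rceil$ and $\ell_1:=W\ell_0$. In the arc $[1,n-W]$, place arcs $\Omega_0,\dots,\Omega_h$ of length $\ell_0$, called \emph{windows}, as follows. The first window starts at $1$, the last ends at $n-W$, and consecutive starting points differ by between $\ell_1$ and $2\ell_1$. In particular $h\ell_1\le n$.

In each window fix at least $\ell_0/(3W^6)$ arcs of length $W^6$, called \emph{slots}. We leave at least $3W$ sites between any two slots, and between each slot and the ends of its window. The \emph{slot entries} are the entries of $\BX$ with both indices in the same slot.

Let $\Gamma_p$ be the first slot of $\Omega_p$ that is an insulator, or simply the first slot if there is none. Different windows lack an insulator independently, each with probability at most
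$$(1-e^{-W^8})^{\ell_0/(3W^6)}\le1/W.$$
For $p<q$, let $\Lambda_{p,q}$ be the arc from the start of $\Gamma_p$ to the end of $\Gamma_q$. It is a function of the slot entries.

\medskip\noindent{\it Consecutive windows.}
Remove from $\Lambda_{p,p+1}$ the $W$ sites just after $\Omega_p$ and the $W$ sites just before $\Omega_{p+1}$. What remains is a deterministic middle arc, to which Theorem \ref{thm:arc} applies, and two subsets of windows, to which Lemma \ref{lem:apriori} applies. By Lemma \ref{lem:glue}, uniformly in $p$,
\begin{equation}\label{eq:consec}
\E\Delta(\Lambda_{p,p+1})\le o(\ell_1)+C\ell_0=o(\ell_1).
\end{equation}

\noindent{\it Distant windows.}
Let $q=p+j$ with $j\ge2$. For $p<e<q$, let $A_e$ and $B_e$ be the parts of $\Lambda_{p,q}$ before and after $\Gamma_e$. Call the pair $(p,q)$ \emph{stuck} if $z$ is regular and each such $e$ fails in one of the following ways:
\begin{enumerate}[(a)]
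\item $\Gamma_e$ is not an insulator;
\item $\Gamma_e$ is an insulator, but $A_e$ is not good for it;
\item $\Gamma_e$ is an insulator, but $B_e$ is not good for it.
\end{enumerate}

Condition on a regular $z$ and on the slot entries. The last $2W$ sites of $A_e$ meet no slot, and they do not meet $A_{e'}\cup\Gamma_{e'}$ for $e'<e$. So by Lemma \ref{lem:good}, (b) has probability at most $C/W$, even given which earlier indices satisfy (b). Hence any $u$ prescribed indices all satisfy (b) with probability at most $(C/W)^u$. The same bound holds for (c), by going from right to left. For (a) it holds by the independence of the windows.

If $(p,q)$ is stuck, then at least $(j-1)/3$ indices fail in the same way. Thus
$$\P\big((p,p+j)\text{ is stuck}\big)\le3\cdot2^j(C/W)^{(j-1)/3}.$$
By Lemma \ref{lem:apriori}, uniformly in $p$,
\begin{equation}\label{eq:stuck}
\sum_{j\ge2}\E\big[\Delta(\Lambda_{p,p+j})\mathbf 1_{\{(p,p+j)\text{ is stuck}\}}\big]\le C\ell_1\sum_{j\ge2}j\,2^{j/2}(C/W)^{(j-1)/6}=o(\ell_1).
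\end{equation}

\noindent{\it Splitting.}
Let $z$ be regular. If $q\ge p+2$ and $(p,q)$ is not stuck, Lemma \ref{lem:split} provides $p<e<q$ with
$$\Delta(\Lambda_{p,q})\le\Delta(\Lambda_{p,e})+\Delta(\Lambda_{e,q})+W^7.$$
Starting from $(0,h)$, we split until every pair is consecutive or stuck. This takes fewer than $h$ splits. Since deficits are nonnegative,
$$\Delta(\Lambda_{0,h})\le hW^7+\sum_{p<h}\Delta(\Lambda_{p,p+1})+\sum_{(p,q)\text{ stuck}}\Delta(\Lambda_{p,q}).$$
By \eqref{eq:consec} and \eqref{eq:stuck}, the right side has expectation $o(h\ell_1)=o(n)$. By Lemma \ref{lem:apriori}, the values of $z$ that are not regular contribute $O(nW^{-1/4})$. Therefore $\E\Delta(\Lambda_{0,h})=o(n)$.

\medskip\noindent{\it Closing the circle.}
The complement of $\Lambda_{0,h}$ is an arc with at least $7W$ sites, contained in a deterministic arc of length $2\ell_0+W$. Its first $W$ and last $W$ sites meet no slot, and we take them as $\Sigma$ in Lemma \ref{lem:glue}. Using Lemma \ref{lem:apriori} for the rest of the complement, we conclude that
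$$\E\Delta(\T)\le\E\Delta(\Lambda_{0,h})+C\ell_0+Cn\sqrt W e^{-c\sqrt W}=o(n).$$
Theorem \ref{thm:main} now follows from Lemma \ref{lem:reduce}.\qed

\appendix

\section{Proof of Lemma \ref{lem:sing}}\label{sec:app}

Put $N:=|\Lambda|$ and $s_*:=\max s_{ij}=O(W^{-d})$. Both statements concern averages of a Lipschitz function of the singular values. Replace $\xi$ by a bounded variable $\hat\xi$ with mean zero and unit variance. By the Hoffman--Wielandt inequality for singular values, this changes the averages by $O_\eta((\E|\xi-\hat\xi|^2)^{1/2})$ in $L^1$, which can be made arbitrarily small. So we may assume that $\xi$ is bounded. We fix $z\ne0$, and integrate over $z$ at the end by dominated convergence.

\subsection{Part (i)}
The hypothesis forces $N\to\infty$. Expand the expected normalized trace of a word of length $k$ in $\BX_\Lambda$ and $\BX_\Lambda^*$ as a sum over closed walks. Only walks that use each of their entries at least twice contribute, so they visit $v\le k/2+1$ vertices. Summing over the vertices along a spanning tree shows that each pattern contributes $O(s_*^{k/2-v+1})$.

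The surviving patterns are thus the trees in which every edge is used once by $\BX_\Lambda$ and once by $\BX_\Lambda^*$. By condition (i) of Definition \ref{def:B0}, each of them contributes $1-O_k(\leak(\Lambda)+s_*)$. The limit is therefore the same as for the Ginibre ensemble. The same count, applied to two walks sharing an entry, bounds the variance by $O_k(1/N)$.

Hence all moments of the squared singular values of $\BM_\Lambda$ converge in $L^2$ to those given by $\nu_z$. Since $\nu_z$ has compact support, part (i) follows.

\subsection{Part (ii)}
That symmetry of the profile yields such a bound was observed in \cite{CHNR}. Let
$$\BR:=\begin{pmatrix}-\sqrt{-1}\eta\BI&\BM_\Lambda\\ \BM_\Lambda^*&-\sqrt{-1}\eta\BI\end{pmatrix}^{-1},$$
so that $\|\BR\|\le1/\eta$. The two diagonal entries of $\BR$ attached to a site $i$ are $\sqrt{-1}g_i$ and $\sqrt{-1}\tilde g_i$, where
$$g_i:=\eta(\BM_\Lambda\BM_\Lambda^*+\eta^2)^{-1}_{ii},\qquad\tilde g_i:=\eta(\BM_\Lambda^*\BM_\Lambda+\eta^2)^{-1}_{ii}.$$
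Since $\BX^{\rm T}$ has the same law as $\BX$, we have $\E g_i=\E\tilde g_i$.

Removing a site, or resampling a row of $\BX$, changes $\BR$ by a matrix of bounded rank and norm at most $2/\eta$. So it changes $\sum_js_{ij}g_j$ and $\sum_js_{ij}\tilde g_j$ by $O(s_*/\eta)$. By the Efron--Stein inequality, these sums have variance $O(Ns_*^2/\eta^2)=o(1)$.

Let $\BR_{[i]}$ be the $2\times2$ block of $\BR$ attached to $i$. The Schur complement formula expresses $\BR_{[i]}^{-1}$ through $\BX_{ii}$ and four quadratic or bilinear forms in the $i$-th row and column. Their matrices are blocks of the resolvent with the site $i$ removed. Given that resolvent, each form has variance $O(s_*/\eta^2)$, and the two bilinear forms have mean zero. It follows that, in $L^2$ and uniformly in $i$,
$$\BR_{[i]}^{-1}=-\begin{pmatrix}\sqrt{-1}\alpha_i&z\\ \bar z&\sqrt{-1}\alpha_i\end{pmatrix}+o(1),\qquad\alpha_i:=\eta+\sum_{j\in\Lambda}s_{ij}\E g_j.$$
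Both matrices have inverses of norm at most $1/\eta$. Inverting, we obtain
$$\E g_i=\frac{\alpha_i}{\alpha_i^2+|z|^2}+o(1)\le\frac1{2|z|}+o(1).$$
The average of $1/(2|z|)$ over the disk is $1/R_0\le1$, which proves part (ii).\qed

\end{document}
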